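# Polynomial degree bounds for the fundamental invariants of the determinant, the permanent, and matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bürgisser and Ikenmeyer attached to every polystable form or tensor a fundamental invariant, which cuts out the boundary of its orbit. For the determinant, the permanent, and the matrix multiplication tensor they bounded its degree from below, and they identified it subject to open problems of Alon–Tarsi type. We prove an unconditional upper bound. For all three objects on $n\times n$ matrices, the fundamental invariant has degree at most $n^4(\log n)^{O(1)}$. Moreover, above this bound, every degree permitted by the stabilizer contains an invariant that does not vanish at the object. The invariants are Haar integrals whose integrands are constructed to have almost constant phase.

## 1 Introduction

### 1.1 Motivation

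Geometric complexity theory [MS] approaches lower bounds through the coordinate rings of orbit closures. Its central examples are the determinant $\det_n$, the permanent $\mathrm{per}_n$, and the matrix multiplication tensor $\langle n,n,n\rangle$. Put $m=n^2$. The first two are forms in $\mathrm{Sym}^n\mathbb C^m$, acted on by $G=\mathrm{GL}_m$. The third lies in $\otimes^3\mathbb C^m$, acted on by $G=\mathrm{GL}_m^3$.

The coordinate ring of an orbit $Gw$ is determined by the stabilizer of $w$. The coordinate ring of $\overline{Gw}$ is far less accessible. Bürgisser and Ikenmeyer [BI] showed that for polystable $w$ the first ring arises from the second by inverting a single function, the *fundamental invariant* $\Phi_w$. Any quantitative use of this fact requires an upper bound on the degree of $\Phi_w$.

### 1.2 Results

Let $w$ be one of the three objects, with $n\ge3$. The *degree monoid* $\mathcal E(w)$ consists of the degrees of the homogeneous SL-invariants that do not vanish at $w$. Its least positive element $e(w)$ is the degree of $\Phi_w$.

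The *stabilizer period* $a(w)$ is the order of the image of the stabilizer under $\det g$, respectively $\det g_1\det g_2\det g_3$. It is $1$ or $2$ for the two forms and $1$ for the tensor [BI, Thms. 2.5, 2.6, Cor. 4.6]. Put $b(w)=n\,a(w)$ for the forms and $b(w)=n^2$ for the tensor. Then $\mathcal E(w)$ generates the group $b(w)\mathbb Z$ [BI, Thms. 3.4, 5.3]. Hence it contains all sufficiently large multiples of $b(w)$, but this gives no threshold.

The main results of [BI] on the minimal degree (Theorems 3.15 and 5.11) give the lower bounds in
$$
n^2\le e(\det\nolimits_n),\ e(\mathrm{per}_n)\le n^4(\log n)^C,\qquad
n^3\le e(\langle n,n,n\rangle)\le n^4(\log n)^C .
$$
We prove the upper bounds, with an absolute constant $C$. In fact, every multiple of $b(w)$ above $n^4(\log n)^C$ belongs to $\mathcal E(w)$ (Theorem 3.1). In particular, the boundary of each of the three orbits is cut out by one equation of polynomial degree (Corollary 3.2).

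Equality in the lower bounds amounts to the nonvanishing of certain signed counts. This was verified for the two forms with $n=2,4$ in [BI], and for $\langle2,2,2\rangle$ by Li, Zhang, and Xia [LZX]. We do not settle it in general; see Section 3.5. The work [LZX] and that of Amanov and Yeliussizov [AY] also bound the minimal degree of generic tensors, which gives no upper bound at a prescribed point. The published upper bounds known to us that apply to our objects come from Derksen's general theorem [De] and are exponential. Derksen and Makam [DM] showed that exponential degrees are unavoidable for some tuples of cubic forms and tensors.

Our starting point is averaging over the unitary group. Kumar and Landsberg [KL] related such integrals to the Alon–Tarsi conjecture. Franks and Walter [FW] evaluated $\int\langle w,gw\rangle^d\,dg$ by Laplace's method, for fixed $w$ and $d\to\infty$. We need $d$ barely larger than the dimension of the group, and there the oscillation of the integrand cannot be neglected. We cancel the phase by a holomorphic correction. The cancellation works only for $g$ close to the stabilizer in operator norm. We show that almost all of the mass lies there, by testing $g$ against perturbations of low rank.

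### 1.3 Organisation of the paper

Section 2 contains the estimates that the three objects have in common. In Section 3 we construct the invariants, assuming a quantitative version of the description of the stabilizers. That statement is proved in Section 4, first for the forms and then for the tensor.

## 2 Moments of forms and tensors

Throughout, $C$ denotes an absolute constant that may change from line to line, and $n$ is large unless stated otherwise.

### 2.1 The unitary setting

Let $V=\mathbb C^n\otimes\mathbb C^n$. We scale $w$ to a unit vector and treat two cases together.

* **Forms.** Here $W=\mathrm{Sym}^nV\subseteq V^{\otimes n}$, $\mathfrak g=\mathrm{End}(V)$, and $\mu=n$. After separating row and column indices, $w=\omega\otimes\omega$, where $\omega=(n!)^{-1/2}\sum_{\pi\in S_n}\pm|\pi(1)\cdots\pi(n)\rangle$. The sign is $\mathrm{sgn}\,\pi$ for the determinant and $+$ for the permanent.
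* **Tensors.** Here $W=V^{\otimes3}$, $\mathfrak g=\mathrm{End}(V)^{\oplus3}$, $\mu=m$, and $w=n^{-3/2}\sum_{i,j,l}|(ij)(jl)(li)\rangle$.

In both cases $b(w)=\mu\,a(w)$. We view $\mathfrak g$ as an algebra of matrices on $V$ or $V^{\oplus3}$. Trace, determinant, and rank refer to this realization. Let $K\subseteq G$ be the group of unitary elements and $H$ the stabilizer of $w$ in $K$. We write $\hat\xi$ for the Lie algebra action of $\xi\in\mathfrak g$ on $W$. Inner products are linear in the second argument.

For each tensor slot we have $w=m^{-1/2}\sum_v|v\rangle\otimes J|v\rangle$, where $J$ is an isometry from $V$ into the remaining slots. Therefore
$$
\langle w,(x\otimes y)w\rangle=\tfrac1m\mathrm{tr}\big(x\,(J^*yJ)^T\big),\qquad \mu\langle w,\hat\xi w\rangle=\mathrm{tr}\,\xi. \tag{2.1}
$$

**Lemma 2.1.** *Let $\Omega\supseteq Kw$ be compact and stable under scalars of modulus at most one. Let $F$ be holomorphic near $\Omega$, and let $c\in\mathbb N$. If $\int_KF(gw)\det(g)^{-c}dg\ne0$, then $\mu c\in\mathcal E(w)$.*

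*Proof.* The expansion of $F$ into homogeneous polynomials converges uniformly on $\Omega$. So for some term $F_d$, the polynomial $P(z)=\int_KF_d(gz)\det(g)^{-c}dg$ is nonzero at $w$. We have $P(gz)=\det(g)^cP(z)$ for $g\in K$, and hence for $g\in G$ by Zariski density. Scalar $g$ give $d=\mu c$. ∎

### 2.2 Moment bounds

We write $\|\xi\|$, $\|\xi\|_2$, $\|\xi\|_1$ for the operator, Frobenius, and trace norms. Put
$$
\|\xi\|_\circ=\max\{\|\xi\|_2/\sqrt\mu,\ |\mathrm{tr}\,\xi|/\mu\},\qquad \|\xi\|_*=\max\{\|\xi\|,\|\xi\|_\circ\}.
$$
Then $\|\xi\zeta\|_1\le\mu\|\xi\|_\circ\|\zeta\|_\circ$, and both $\|\xi\zeta\|_\circ$ and $\|\zeta\xi\|_\circ$ are at most $\|\xi\|_*\|\zeta\|_\circ$. So $\|\cdot\|_*$ is submultiplicative. For tensors we have $\|\xi\|_*\le3\|\xi\|$. Let $(n)_l=n(n-1)\cdots(n-l+1)$.

**Lemma 2.2.**

1. *For forms, $l\le n$, and $x_1,\dots,x_l\in\mathfrak g$,*
$$(n)_l\,|\langle w,(x_1\otimes\cdots\otimes x_l\otimes1)w\rangle|\le e^l\,(l!)^4\prod_i\min\{\|x_i\|_\circ,\|x_i\|_1/n\}.$$
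2. *Let $j\ge2$, let all $\|\xi_i\|_*\le1$, and let $a\ne b$ be two indices. Then*
$$|\langle w,\hat\xi_1\cdots\hat\xi_jw\rangle|\le(Cj)^{Cj}\min\{\|\xi_a\|_1/\mu,\ \|\xi_a\|_\circ\|\xi_b\|_\circ\}.$$
3. *For $g\in K$ we have $\mu|\langle gw,\hat\zeta\hat\xi w\rangle|\le C\|\zeta\|_1\|\xi\|_*$.*

*Proof.* 1. Tracing out all but $l$ slots of $\omega\omega^*$ gives the matrix with entries
$$
\frac1{(n)_l}\Big(\sum_{\pi\in S_l}\pm\prod_i\delta_{a_i,a'_{\pi(i)}}\Big)\prod_i\Big(1-\sum_{i'<i}\delta_{a_{i'},a_i}\Big).
$$
The last product is the indicator that the $a_i$ are distinct, and it expands into $l!$ terms. Thus $(n)_l^2$ times the inner product is a signed sum of $(l!)^4$ expressions $\sum\prod_ix_i(a_ib_i;a_i'b_i')$. In each of them, the indices are identified in classes, and every class contains a primed and an unprimed index.

A class that meets only one factor produces a partial trace of that factor. After summing over such classes, the $i$th factor is an array $y_i$ consisting of some of the entries of $x_i$, of a partial trace of $x_i$, or of $\mathrm{tr}\,x_i$. A partial trace has Frobenius norm at most $\sqrt n\|x_i\|_2$ and at most $\|x_i\|_1$. Hence $\|y_i\|_2\le\min\{n\|x_i\|_\circ,\|x_i\|_1\}$.

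Each remaining summation variable occurs in at least two factors. Cauchy–Schwarz, applied to one variable at a time, bounds the sum by $\prod_i\|y_i\|_2$. Finally, $n^l\le e^l(n)_l$.

2. For forms, the product of the $\hat\xi_i$ expands over the at most $j^j$ set partitions of $\{1,\dots,j\}$. Each partition contributes a term as in part 1, in which the $x_i$ are the ordered products over the blocks. All of them satisfy $\|x_i\|_*\le1$. The block containing $a$ has $\|x_i\|_1\le\|\xi_a\|_1$ and $\|x_i\|_\circ\le\|\xi_a\|_\circ$, and likewise for $b$. A block containing both has $\|x_i\|_1/n\le\|\xi_a\|_\circ\|\xi_b\|_\circ$.

For tensors there are $3^j$ terms $\langle w,(x_1\otimes x_2\otimes x_3)w\rangle$. By (2.1) and Cauchy–Schwarz, each has modulus at most $\frac1m\min\{\|x_1\|_1\|x_2\|,\|x_1\|_2\|x_2\|_2\}\|x_3\|$. The same holds for any order of the three slots.

3. We may assume $\zeta=uv^*$ with unit vectors $u,v$ in one copy of $V$. For $z,z'\in W$, Cauchy–Schwarz gives
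$$|\mu\langle z,\hat\zeta z'\rangle|^2\le\mu\langle z,\widehat{uu^*}z\rangle\cdot\mu\langle z',\widehat{vv^*}z'\rangle.$$
For $z=gw$ the first factor equals $1$. For $z'=\hat\xi w$ the second is at most $C\|\xi\|_*^2$ by part 2. ∎

### 2.3 The linearized orbit map

Put $f(z)=\langle w,z\rangle$. Define linear maps $\Psi\colon W\to\mathfrak g$ and $L\colon\mathfrak g\to\mathfrak g$ by
$$
\mathrm{tr}(\zeta\,\Psi(z))=\mu\langle w,\hat\zeta z\rangle,\qquad L\xi=\Psi(\hat\xi w).
$$
By (2.1) we have $\Psi(w)=1$ and
$$
\Psi(gw)=g\,\Gamma(g). \tag{2.2}
$$
Here each component of $\Gamma(g)$ is $(J^*g'J)^T$, where $g'$ is the action of $g$ on the remaining slots. In particular, $\|\Psi(gw)\|\le1$ for $g\in K$.

The form $(\xi,\zeta)_L=\mathrm{tr}(\xi L\zeta)$ is symmetric by (2.1), and $(\xi^*,\xi)_L=\mu\|\hat\xi w\|^2$. So $L$ is positive semidefinite and commutes with taking adjoints. Its kernel $\mathfrak h$ is the Lie algebra of the stabilizer of $w$ in $G$. Let $\mathfrak p=\mathfrak h^\perp$, and write $\xi=\xi_{\mathfrak h}+\xi_{\mathfrak p}$. Let $L^+$ be the inverse of $L$ on $\mathfrak p$, extended by zero on $\mathfrak h$.

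**Lemma 2.3.**

1. *We have $\|\xi_{\mathfrak p}\|_\circ/C\le\|\hat\xi w\|\le C\|\xi\|_\circ$.*
2. *The projection onto $\mathfrak p$ has norm at most $C$, for $\|\cdot\|$ and for $\|\cdot\|_*$.*
3. *We have $\|L^+x\|\le C\|x\|$, and $\|L^+x\|_\circ\le C(|\lambda|+\|x-\lambda\|_2/\sqrt\mu)$ for all $\lambda\in\mathbb C$.*

*Proof.* For forms, the case $l=2$ of the formula in the preceding proof gives
$$L=\mathrm{id}+\tfrac1{n-1}M\otimes M.$$
Here $Ma=\mathrm{tr}(a)1-a$ for the determinant, and $Ma=\mathrm{tr}(a)1+a-2\,\mathrm{diag}(a)$ for the permanent. The operator $M$ has eigenvalue $n-1$ on the scalars, and its other eigenvalues lie in $\{1,-1\}$. Thus $L1=n\cdot1$, and the other eigenvalues of $L$ lie in $\{0,2,1\pm\frac1{n-1}\}$.

The spectral projections are signed sums of boundedly many tensor products of the maps $\mathrm{id}$, $\mathrm{diag}$, and $a\mapsto\frac1n\mathrm{tr}(a)1$. These products are averages of unitary conjugations, so they do not increase $\|\cdot\|$. All claims follow by splitting off the scalar part, since $\|1\|_\circ=n$.

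For tensors, each of the three summands of $\mathfrak g$ embeds isometrically into $W$ by $\xi\mapsto\sqrt m\,\hat\xi w$. Identify $W$ with $\mathrm{End}(\mathbb C^n)^{\otimes3}$, so that $w$ is a multiple of the identity. Each image then consists of the elements that are scalar in one specified factor. The projections onto the three images commute, so the eigenvalues of $L$ lie in $\{0,1,2,3\}$. Hence $L^+$ and the projection onto $\mathfrak p$ are fixed polynomials in $L$. Moreover, $\|L\xi\|\le3\|\xi\|$ by (2.2). ∎

For forms, the proof also shows that $\mathfrak h$ consists of the $a\otimes1+1\otimes b$ with $a,b$ traceless, where $a,b$ are diagonal in the case of the permanent.

We record two consequences. The matrix $\Psi(z)-f(z)$ is traceless. Pairing it with its adjoint and using part 1 gives
$$
\|\Psi(z)-f(z)\|_2\le C\sqrt\mu\,\|z-w\|. \tag{2.3}
$$
Next, let $\ell(\zeta)=\mathrm{tr}(x\zeta)$ satisfy $|\ell(\zeta)|\le\min\{\|\zeta\|_1,\mu\|\zeta\|_\circ\}$ on $\mathfrak g$. Then $\|x\|\le1$, and the traceless part of $x$ has Frobenius norm at most $\sqrt\mu$. By part 3, the element $q=L^+x\in\mathfrak p$ satisfies
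$$
\ell=(q,\cdot)_L\ \text{ on }\mathfrak p,\qquad\|q\|_*\le C. \tag{2.4}
$$

## 3 Minimal degree for the three objects

**Theorem 3.1.** *There is an absolute constant $C$ with the following property. Let $n\ge3$, and let $w$ be $\det_n$, $\mathrm{per}_n$, or $\langle n,n,n\rangle$. An integer $d\ge n^4(\log n)^C$ lies in $\mathcal E(w)$ if and only if $b(w)$ divides $d$.*

Combining this with [BI, Prop. 3.9, Thm. 5.8], we obtain the following.

**Corollary 3.2.** *The fundamental invariant $\Phi_w$ has degree at most $n^4(\log n)^{O(1)}$. Hence one polynomial of at most this degree cuts out $\overline{Gw}\setminus Gw$ as a subset of $\overline{Gw}$, and $\mathcal O(Gw)$ is the localization of $\mathcal O(\overline{Gw})$ at this polynomial.*

### 3.1 Almost maximal points

We fix the parameters
$$
k=\lceil10\log_2n\rceil,\qquad\eta=k^{-p},\qquad\sigma=\eta^{3/2},\qquad\varepsilon=\sigma^4 .
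$$
Here $p$ is a large absolute constant. No constant $C$ in the estimates below depends on $p$. We choose $p$ after these constants, and then let $n$ be large. We write $A\lesssim B$ for $A\le k^CB$.

**Definition 3.3.** An element $g\in K$ is *almost maximal* if $\|gw-w\|\le\varepsilon$ and
$$
\mu\,\mathrm{Re}\big(f(ugw)-f(gw)\big)\le\sigma\|u-1\|_1+\varepsilon\,\mathrm{rk}(u-1) \tag{3.1}
$$
for all $u\in K$ with $\mathrm{rk}(u-1)\le4\mu/n$.

This property depends only on the coset $gH$. The next theorem is proved in Section 4.

**Theorem 3.4.** *Every almost maximal $g$ can be written as $e^\xi h$, where $h\in H$ and $\xi\in\mathfrak p$ is skew-Hermitian with $\|\xi\|_*\le C\sigma$.*

### 3.2 The phase near the stabilizer

For $\xi\in\mathfrak p$ put
$$
N(\xi)=\sum_{j=2}^k\frac{L^+\Psi(\hat\xi^jw)}{j!},\qquad
\varphi(\xi)=\mu\sum_{\substack{3\le j\le k\\ j\text{ odd}}}\frac{\langle w,\hat\xi^jw\rangle}{j!}.
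$$
For small skew-Hermitian $\xi$, the polynomial $\varphi(\xi)$ approximates the unwanted phase $i\mu\,\mathrm{Im}f(e^\xi w)-\mathrm{tr}\,\xi$. The element $\xi+N(\xi)$ approximates $L^+(\Psi(e^\xi w)-1)$, which is an affine function of the point $e^\xi w$. We express the first quantity through the second.

**Lemma 3.5.** *There are $\rho=k^{-C}$ and a holomorphic function $Q$ on $\{y\in\mathfrak p:\|y\|_*<\rho\}$ such that:*

1. *$Q(\xi+N(\xi))=\varphi(\xi)$ for $\|\xi\|_*\le\rho/2$;*
2. *$|Q(y)|\lesssim\mu\|y\|_*\|y\|_\circ^2$;*
3. *$dQ_y=(q,\cdot)_L$ for some $q\in\mathfrak p$ with $\|q\|_*\lesssim\|y\|_*^2$.*

*Proof.* Let $3\le j\le k+1$, and fix all arguments of $\mu\langle w,\hat\xi_1\cdots\hat\xi_jw\rangle$ except one. By Lemma 2.2(2) and (2.4), the resulting linear form on $\mathfrak p$ is $(q,\cdot)_L$, where $\|q\|_*$ is at most $k^{Cj}$ times the product of the $*$-norms of the fixed arguments. For $\zeta\in\mathfrak p$ we have
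$$(\zeta,N(\xi))_L=\mu\sum_{j=2}^k\langle w,\hat\zeta\hat\xi^jw\rangle/j!\,.$$
Hence we can choose $\rho=k^{-C}$ so that the following statements hold for $\|\xi\|_*\le2\rho$.

* The derivative $dN_\xi$ and its transpose with respect to $(\cdot,\cdot)_L$ have norm at most $1/2$ for $\|\cdot\|_*$.
* We have $d\varphi_\xi=(q_0,\cdot)_L$ with $\|q_0\|_*\lesssim\|\xi\|_*^2$.
* We have $|\varphi(\xi)|\lesssim\mu\|\xi\|_*\|\xi\|_\circ^2$ and $\|N(\xi)\|_\circ\le\frac12\|\xi\|_\circ$.

The third statement uses the second bound in Lemma 2.2(2). For the estimate of $N(\xi)$, take $\zeta=N(\xi)^*$ and apply Lemma 2.3(1).

By the contraction principle, for $\|y\|_*<\rho$ the equation $\xi+N(\xi)=y$ has a unique solution with $\|\xi\|_*\le2\rho$. It depends holomorphically on $y$, and it satisfies $\|\xi\|_*\le2\|y\|_*$ and $\|\xi\|_\circ\le2\|y\|_\circ$. Put $Q(y)=\varphi(\xi)$. Then parts 1 and 2 hold, and part 3 holds with $q=(1+dN_\xi^T)^{-1}q_0$. ∎

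### 3.3 Constructing the integrand

Lemma 2.1 needs a function that is holomorphic near the whole set
$$
\Omega=\{z\in W:\|z\|\le1,\ \|\Psi(z)\|\le1\}.
$$
We therefore replace $\Psi(z)-1$ by a holomorphic truncation. For $x\in\mathfrak g$ with $\|x\|<1+\eta$, put
$$
R=\eta(1+\eta-x)^{-1},\qquad U=1-R=(1-x)R/\eta,\qquad
\chi(x)=-\eta\sum_{j=1}^kU^j=(x-1)(1-U^k).
$$
If $\|x\|\le1$, then $\|(1+\eta-x)v\|^2\ge\eta^2\|v\|^2+\|(1-x)v\|^2$ for all $v$. Thus $R$ and $U$ are contractions, and $\|\chi(x)\|\le k\eta$. If $R',U'$ belong to $x'$, then
$$
R-R'=R(x-x')R'/\eta,\qquad \chi(x)-\chi(x')=\sum_{a+b<k}U^aR\,(x-x')\,R'U'^b, \tag{3.2}
$$
where $a,b\ge0$.

Define $y(z)=L^+\chi(\Psi(z))$. We claim that for $z\in\Omega$,
$$
\|y(z)\|\lesssim\eta,\qquad\|y(z)\|_\circ\lesssim\min\{\sqrt\eta,\ \|z-w\|\}. \tag{3.3}
$$
The first bound follows from Lemma 2.3(3). For the second, apply (3.2) with $x=\Psi(z)$ and the scalar $x'=f=f(z)$. Together with (2.3) and Lemma 2.3(3), this gives
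$$\|y(z)\|_\circ\lesssim|\chi(f)|+|R(f)|\,\|z-w\|.$$
Now $|\chi(f)|\le\min\{k\eta,2\|z-w\|\}$. Also $|R(f)|\le1$ and $|R(f)|^2\|z-w\|^2\le2|R(f)|\,|1-f|\le2\eta$. This proves (3.3).

For $p$ large, (3.3) gives $\|y(z)\|_*<\rho$. So the function
$$
S(z)=\mu(f(z)-1)-Q(y(z))
$$
is holomorphic near $\Omega$.

**Proposition 3.6.** *Let $g\in K$ and $z=gw$.*

1. *We have $-\mu\|z-w\|^2\le\mathrm{Re}\,S(z)\le-\frac\mu4\|z-w\|^2$.*
2. *If $\|z-w\|\le\varepsilon$, $u\in K$, and $\mathrm{rk}(u-1)\le4\mu/n$, then $|Q(y(uz))-Q(y(z))|\le\sigma\|u-1\|_1$.*
3. *Let $g$ be almost maximal, and let $c$ be a positive multiple of $a(w)$ with $\mu c\le n^5$. Then $e^{cS(z)}\det(g)^{-c}$ has argument $O(n^{-2})$.*

*Proof.* 1. We have $\mathrm{Re}f(z)-1=-\frac12\|z-w\|^2$. Lemma 3.5(2) and (3.3) give $|Q(y(z))|\lesssim\sqrt\eta\,\mu\|z-w\|^2$.

2. Let $\zeta$ be the principal logarithm of $u$. Then $\|\zeta\|_1\le2\|u-1\|_1$ and $\|\zeta\|_\circ\le C/\sqrt n$. So each point $z'=e^{t\zeta}z$ with $0\le t\le1$ satisfies $\|z'-w\|\le\varepsilon+\|\hat\zeta w\|\le\eta$. By (3.3), the element $q$ of Lemma 3.5(3) at $y(z')$ has $\|q\|_*\lesssim\eta^2$. By (3.2),
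$$
\frac d{dt}Q(y(z'))=\mathrm{tr}\big(q'\,\Psi(\hat\zeta z')\big)=\mu\langle w,\hat q'\hat\zeta z'\rangle,\qquad q'=\sum_{a+b<k}RU^b\,q\,U^aR,
$$
where $R,U$ belong to $\Psi(z')$.

Clearly $\|q'\|\le k^2\|q\|$ and $\|q'\|_2\le k^2\|q\|_2$. Moreover, $\mathrm{tr}\,q'=\mathrm{tr}(q\,\psi(\Psi(z')))$, where $\psi=\sum_{a+b<k}R^2U^{a+b}$. Telescoping with (3.2) and using (2.3), we get
$$\|\psi(\Psi(z'))-\psi(f(z'))\|_2\lesssim\sqrt\mu\,\|z'-w\|/\eta\le\sqrt\mu .$$
Hence $|\mathrm{tr}\,q'|\lesssim|\mathrm{tr}\,q|+\sqrt\mu\|q\|_2$, and so $\|q'\|_*\lesssim\eta^2$. By Lemma 2.2(3), applied to adjoints, the derivative has modulus $\lesssim\eta^2\|\zeta\|_1$. For $p$ large this is at most $\sigma\|u-1\|_1$.

3. Write $g=e^\xi h$ as in Theorem 3.4. Then $z=e^\xi w$ and $\det(g)^c=e^{c\,\mathrm{tr}\,\xi}$. Differentiating $\Psi(e^{t\xi}w)$ and applying Lemma 2.2(3) gives $\|\Psi(z)-1\|\le C\sigma\le\eta/2$. Thus $\|U^k\|\le2^{-k}\le n^{-10}$.

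Since $\hat\xi$ is skew-Hermitian, Taylor's formula and Lemma 2.2(2) give
$$\Big\|z-\sum_{j\le k}\hat\xi^jw/j!\Big\|\le\|\hat\xi^{k+1}w\|\le(k^C\sigma)^{k+1}\le n^{-10}.$$
We also have the crude bounds $\|\Psi(v)\|\le m\|v\|$ and $\|L^+x\|_*\le Cn\|x\|$. Therefore $\|y(z)-\xi-N(\xi)\|_*\le Cn^{-7}$. Lemmas 3.5 and 2.3(1) now give $Q(y(z))=\varphi(\xi)+O(\mu n^{-7})$.

The number $\langle w,\hat\xi^jw\rangle$ is real for even $j$ and purely imaginary for odd $j$. By (2.1), it follows that $i\,\mathrm{Im}\,S(z)=\mathrm{tr}\,\xi+O(\mu n^{-7})$. Multiplying by $c$ proves the claim. ∎

### 3.4 Proof of Theorem 3.1

Divisibility by $b(w)$ is necessary by [BI, Thms. 3.4, 5.3]. For the converse, let $c$ be a multiple of $a(w)$ with
$$m^2\varepsilon^{-3}\le\mu c\le n^5.$$
Put $Z=\int_Ke^{c\,\mathrm{Re}\,S(gw)}dg$. Let $\nu$ be the probability measure on $K$ with density $e^{c\,\mathrm{Re}\,S(gw)}/Z$. We show that the almost maximal elements have $\nu$-measure $1-o(1)$.

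By a packing argument, the ball $\|g-1\|\le n^{-4}$ has Haar measure at least $n^{-Cm^2}$. On this ball $\|gw-w\|\le n^{-3}$. So Proposition 3.6(1) gives $Z\ge n^{-Cm^2}$, and then
$$\nu(\|gw-w\|>\varepsilon)\le n^{Cm^2}e^{-m^2/(4\varepsilon)}=o(1).$$

For fixed $u\in K$ put $\Delta_u(g)=\mathrm{Re}(S(ugw)-S(gw))$. Invariance of the Haar measure gives $\int e^{c\Delta_u}d\nu=1$. Since $c\ge m\varepsilon^{-3}$, Markov's inequality yields
$$\nu(\Delta_u>\varepsilon r/2)\le e^{-rm/(2\varepsilon^2)}.$$
The set of $u$ with $\mathrm{rk}(u-1)=r$ contains an $n^{-3}$-net in operator norm with at most $n^{Crm}$ elements, as one sees by approximating $r$ eigenvectors and eigenvalues. We take a union bound over these nets for $1\le r\le4\mu/n$. With probability $1-o(1)$, every element $u$ of the nets satisfies $\Delta_u\le\frac\varepsilon2\mathrm{rk}(u-1)$.

If also $\|gw-w\|\le\varepsilon$, then Proposition 3.6(2) gives (3.1) on the nets, with $\varepsilon/2$ in place of $\varepsilon$. Passing from a net to an arbitrary $u$ of the same rank changes both sides by $O(1/n)$. So $g$ is almost maximal.

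Proposition 3.6(3) now shows that
$$\mathrm{Re}\int_Ke^{cS(gw)}\det(g)^{-c}dg=(1-o(1))Z>0 .$$
By Lemma 2.1, $\mathcal E(w)$ contains all multiples of $b(w)$ between $n^4k^{18p}$ and $n^5$. Being closed under addition, it contains all larger multiples as well. The finitely many remaining $n\ge3$ are covered by increasing $C$, since each $\mathcal E(w)$ omits only finitely many positive multiples of $b(w)$. ∎

### 3.5 The remaining gap

Our argument requires the degree to exceed $\dim K\ge n^4$ in order to localize the measure $\nu$. It therefore does not reach the optimal statement, which goes back to [BI] and which we leave open.

**Problem 3.7.** Is $e(\det_n)=e(\mathrm{per}_n)=n^2$ for all even $n$? Is $e(\langle n,n,n\rangle)=n^3$ for all $n$?

## 4 Proof of Theorem 3.4

### 4.1 Three general lemmas

**Lemma 4.1.** *Let $\xi$ be skew-Hermitian, with $\|\xi\|_*$ below a small absolute constant. Then $e^\xi=e^{\xi'}h$, where $h\in H$ and $\xi'\in\mathfrak p$ is skew-Hermitian with $\|\xi'\|_*\le C\|\xi\|_*$.*

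*Proof.* We solve $\log(e^{\zeta_{\mathfrak p}}e^{\zeta_{\mathfrak h}})=\xi$ for skew-Hermitian $\zeta$. The left side equals $\zeta$ plus a power series of order at least two. By submultiplicativity and Lemma 2.3(2), this series has Lipschitz constant at most $Cr$ on a small ball $\|\zeta\|_*\le r$. The contraction principle gives a solution with $\|\zeta\|_*\le2\|\xi\|_*$. ∎

**Lemma 4.2.** *Let $g=e^\xi$ be almost maximal, with $\xi$ skew-Hermitian and $\|\xi\|\le4$. Let $v$ be a unit vector in one copy of $V$ with $\xi v=i\theta v$, and put $g_t=e^{-itvv^*}g$. Suppose that $\delta\ge\sigma$ and $|v^*\Gamma(g_t)v-1|\le\delta$ for all $t$ between $0$ and $\theta$. Then $|\theta|\le C\delta$.*

*Proof.* By (2.2), the derivative of $\mu f(g_tw)$ is $-ie^{i(\theta-t)}v^*\Gamma(g_t)v$. Integrating its real part and applying (3.1) gives $1-\cos\theta\le(\delta+\sigma)|\theta|+\varepsilon$. The claim follows because $|\theta|\le4$ and $\varepsilon\le\delta^2$. ∎

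Let $\tau$ denote the normalized trace, on $\mathbb C^n$ or on $V$, and let $\|x\|_\tau^2=\tau(x^*x)$. Let $E_1=\mathrm{id}\otimes\tau$ and $E_2=\tau\otimes\mathrm{id}$ be the normalized partial traces on $\mathrm{End}(V)$. For a unitary $g$ on $V$ put
$$\pi_i(g)=\int_{U(n)}\|E_i(g^*(a\otimes1)g)\|_\tau^2\,da .$$
If $s$ is the swap of the two factors of $V$, then $\pi_2(g)=\pi_1(gs)$. These quantities are familiar from Zanardi's work on operator entanglement [Za]. Let $D(g)$ be the $\|\cdot\|_\tau$-distance from $g$ to the set of unitaries of the form $a\otimes b$.

**Lemma 4.3.** *We have $D(g)^2\le4(1-\pi_1)$. If $\pi_1\ge\pi_2$ and $\pi_1+\pi_2\ge1-\delta$ with $0\le\delta\le1/5$, then $D(g)^2\le C(\delta+n^{-2})$.*

*Proof.* Take a singular value decomposition $g=\sum_j\sqrt{p_j}\,a_j\otimes b_j$, with $\tau$-orthonormal families $(a_j)$ and $(b_j)$, $\sum_jp_j=1$, and $p_1$ largest. Then $E_1(g^*(a\otimes1)g)=\sum_jp_ja_j^*aa_j$. Averaging the squared norm over $a$ gives $\pi_1=\sum_jp_j^2\le p_1$.

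Put $t=1-p_1$. The operator $\sqrt{p_1}\,a_1\otimes b_1$ has distance $\sqrt t$ from $g$. A nearest unitary to this operator is the tensor product of the polar factors of $a_1$ and $b_1$. So $D(g)^2\le4t$, which proves the first claim.

Under the further assumptions we have $t\le3/5$. The operator $\sqrt{p_1}\,a_1=E_1(g(1\otimes b_1^*))$ is a contraction, so $\|a_1\|\le2$. Likewise $\|b_1\|\le2$. As an element of $\mathrm{End}(\mathbb C^n)^{\otimes2}$, the swap has $n^2$ singular values equal to $1/n$. Hence those of $(a_1\otimes b_1)s$ are at most $4/n$. The triangle inequality for the $\ell^4$-norm of the singular values gives $\pi_2^{1/4}\le\sqrt t+4/\sqrt n$. Therefore
$$t\le1-\pi_1\le\delta+\tfrac32t^2+Cn^{-2}.$$
Since $\frac32t\le\frac9{10}$, the second claim follows. ∎

### 4.2 The determinant and the permanent

Put $\mathfrak h'=\mathfrak h+\mathbb C1$.

**Lemma 4.4.** *Let $g\in K$ satisfy $\|gw-w\|\le\varepsilon$, and let $\xi\in\mathfrak h'$ satisfy $\|\xi\|\le1$. Then the squared Frobenius distance from $g^*\xi g$ to $\mathfrak h'$ is at most $C\varepsilon n$.*

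*Proof.* We may assume that $\xi$ is Hermitian and lies in $\mathfrak h$. Put $\zeta=g^*\xi g$. Both $\zeta_{\mathfrak h}$ and $\zeta_{\mathfrak p}$ have operator norm at most $C$. We have
$$\hat\zeta^2w=\hat\zeta_{\mathfrak p}^2w+\widehat{[\zeta_{\mathfrak h},\zeta_{\mathfrak p}]}\,w.$$
The commutator is traceless, so Lemmas 2.2(2) and 2.3(1) give $\|\hat\zeta^2w\|\le C(1+\|\zeta_{\mathfrak p}\|_\circ^2)$. Since $\hat\xi w=0$,
$$\|\zeta_{\mathfrak p}\|_\circ^2\le C\|\hat\zeta w\|^2=C\langle\hat\xi^2gw,\,gw-w\rangle\le C\varepsilon(1+\|\zeta_{\mathfrak p}\|_\circ^2).$$
Thus $\|\zeta_{\mathfrak p}\|_\circ^2\le C\varepsilon$. ∎

**Proposition 4.5.** *If $g\in K$ and $\|gw-w\|\le\varepsilon$, then $g=e^\xi h$, where $h\in H$ and $\xi$ is skew-Hermitian with $\|\xi\|\le4$ and $\|\xi\|_\circ\le C\sqrt\varepsilon$.*

*Proof.* Suppose that $g'\in K$ satisfies
$$\|g-g'\|_2^2\le C\varepsilon n. \tag{4.1}$$
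Let $\xi_0$ be the traceless part of the principal logarithm of $gg'^{-1}$. Then $g=\lambda e^{\xi_0}g'$ with $|\lambda|=1$, $\|\xi_0\|\le\pi+o(1)$, and $\|\xi_0\|_\circ\le C\sqrt\varepsilon$. Lemma 2.3(1) gives
$$\|\lambda^ng'w-w\|=\|gw-e^{\xi_0}w\|\le C\sqrt\varepsilon. \tag{4.2}$$
If $g'$ is a scalar multiple of an element of $H$, we absorb the scalar into $\lambda$ and obtain $|\lambda^n-1|\le C\sqrt\varepsilon$. The $n$th roots of unity lie in $H$, so we may assume $\lambda=e^{it}$ with $|t|\le C\sqrt\varepsilon/n$. Then $\xi=\xi_0+it$ has the required properties.

It therefore suffices to find such a $g'$. In doing so, we may multiply $g$ on the right by elements of $H$.

*The determinant.* Lemma 4.4, applied to all $a\otimes1$ with $a$ unitary, gives $\pi_1+\pi_2\ge1-C\varepsilon/n$. Since $s\in H$, we may assume $\pi_1\ge\pi_2$. As $1/n\le\varepsilon$, Lemma 4.3 provides a unitary $g'=a\otimes b$ satisfying (4.1). This is a scalar multiple of an element of $H$.

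*The permanent, first step.* Let $A_1,\dots,A_n$ and $B_1,\dots,B_n$ be the projections of $V$ onto the rows and the columns. We call them *lines*. They span $\mathfrak h'$. We show that conjugation by $g$ almost permutes them.

For a line $\ell$ put $P_\ell=g^*\ell g$, $\alpha_i=\mathrm{tr}(P_\ell A_i)/n$, and $\beta_j=\mathrm{tr}(P_\ell B_j)/n$. Both $\alpha$ and $\beta$ are probability vectors. The squared distance from $P_\ell$ to $\mathfrak h'$ is $n\delta_\ell$, where
$$\delta_\ell=1+\tfrac1n-\sum_i\alpha_i^2-\sum_j\beta_j^2 .$$
Apply Lemma 4.4 to $\sum\pm A_i$ and $\sum\pm B_j$, and average over the signs. This gives $\sum_\ell\delta_\ell\le C\varepsilon$.

Fewer than ten rows and ten columns have weight above $1/10$. Their total weight is at most $1+100/n$, because the diagonal entries of $P_\ell$ lie in $[0,1]$. The remaining weights contribute at most $1/5$ to the sum of squares. So some line $\ell'$ has weight $1-t_\ell\ge3/4$.

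Suppose that $\ell'$ is a row, the other case being symmetric, and write $t=t_\ell$. Then $\sum\alpha_i^2\le(1-t)^2+t^2$. The row $\ell'$ contributes at most $1/n$ to each $\beta_j$, so $\sum\beta_j^2\le(n^{-1/2}+t)^2$. Hence $\delta_\ell\ge2t-3t^2-2t/\sqrt n\ge t$. We conclude that
$$\sum_\ell t_\ell\le C\varepsilon,\qquad\|P_\ell-\ell'\|_2^2=2nt_\ell .$$
Distinct lines have squared distance at least $2n-2$. So $\ell\mapsto\ell'$ is a permutation of the lines.

*The permanent, second step.* We claim that the $A_i'$ are all rows or all columns. Let $I$ index those of a majority type, so that $|I|\ge n/2$. Let $\Pi$ be the projection $\sum_{i\in I}A_i'$. If $j\notin I$, then $\|A_j'\Pi\|_2^2=|I|$. On the other hand, $P_{A_j}\le1-P_{A_i}$ for $i\in I$, so
$$\|P_{A_j}\Pi\|_2^2\le\sum_{i\in I}\mathrm{tr}\big((1-P_{A_i})A_i'\big)\le C\varepsilon n.$$
This contradicts $\|P_{A_j}-A_j'\|_2^2\le C\varepsilon n$ and proves the claim.

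Row permutations, column permutations, and $s$ lie in $H$. We may thus assume $\ell'=\ell$ for all lines. Each position $v$ is the intersection of its row and its column, so
$$\sum_v(1-|g_{vv}|^2)\le\sum_\ell\mathrm{tr}\big(\ell(1-P_\ell)\big)\le C\varepsilon n .$$
Hence (4.1) holds for a diagonal unitary. Denote its diagonal entries by $z_{ij}$. By (4.2), we have $|\mathrm{per}(z_{ij})|/n!\ge1-C\varepsilon$.

*The permanent, third step.* We show that $(z_{ij})$ is close to a matrix of rank one; compare the permanent inequalities of Roos [Ro]. Choose uniformly a list of $\lfloor n/2\rfloor$ submatrices of size $2\times2$ with disjoint rows and disjoint columns. Let $\kappa_l$ be the cross ratio $z_{ij}z_{i'j'}/(z_{ij'}z_{i'j})$ of the $l$th submatrix, and put $Y=\frac18\sum_l|1-\kappa_l|^2$.

Picking one of the two diagonals in each submatrix at random, together with the leftover position if $n$ is odd, produces a uniform permutation. So
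$$|\mathrm{per}(z_{ij})|/n!\le\mathbb E\prod_l|1+\kappa_l|/2\le\mathbb E\,e^{-Y}.$$
It follows that $\mathbb E\min(Y,1)\le C\varepsilon$.

The joint law of two of the submatrices is at most twice the product of their laws. Hence $\mathbb EY^2\le\mathbb EY+2(\mathbb EY)^2$. By Cauchy–Schwarz,
$$(\mathbb EY)^2\le\mathbb E\min(Y,1)\cdot\mathbb E(Y+Y^2)\le C\varepsilon\big(\mathbb EY+(\mathbb EY)^2\big).$$
Thus $\mathbb EY\le C\varepsilon$, and the mean of $|1-\kappa|^2$ over all $2\times2$ submatrices is at most $C\varepsilon/n$. For a suitable position $(i',j')$ we obtain
$$\sum_{i,j}|z_{ij}-z_{ij'}z_{i'j}/z_{i'j'}|^2\le C\varepsilon n .$$
So (4.1) holds for a tensor product of two diagonal unitaries. This is a scalar multiple of an element of $H$. ∎

*Proof of Theorem 3.4 for forms.* We first show that $\|\Gamma(e^\zeta)-1\|\le C\|\zeta\|_\circ$ for all skew-Hermitian $\zeta$. Let $\zeta'$ be the Lie algebra action of $\zeta$ on the last $n-1$ slots. Then $\|\Gamma(e^\zeta)-1\|\le\|\zeta'J\|$. For a unit vector $v$, Lemma 2.2(1) with $l=2,3$ gives
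$$\|\zeta'J\bar v\|^2=m\,|\langle w,(vv^*\otimes\zeta'^2)w\rangle|\le C\big(\|\zeta^2\|_1/n+\|\zeta\|_\circ^2\big)\le C\|\zeta\|_\circ^2 .$$

Now let $g$ be almost maximal. We may assume $g=e^\xi$ as in Proposition 4.5. For a unit eigenvector $v$ of $\xi$ and $|t|\le4$, we have $\|\xi-itvv^*\|_\circ\le C\sqrt\varepsilon+4/\sqrt n\le\sigma$. So Lemma 4.2 applies with $\delta=C\sigma$ and gives $\|\xi\|\le C\sigma$. Thus $\|\xi\|_*\le C\sigma$, and Lemma 4.1 finishes the proof. ∎

### 4.3 The matrix multiplication tensor

*Proof of Theorem 3.4 for tensors.* Let $g=(g_1,g_2,g_3)$ be almost maximal. For $x\in\mathrm{End}(V)$, write $x^{(i)}$ for its action on the $i$th slot. Note that $\|x^{(i)}w\|=\|x\|_\tau$.

*Step 1: closeness in the Frobenius norm.* For $a\in U(n)$ we have $(a\otimes1)^{(1)}w=(1\otimes a^T)^{(3)}w$. Put $x=g_1^*(a\otimes1)g_1$. Since $\|gw-w\|\le\varepsilon$, the vector $x^{(1)}w$ lies within $2\varepsilon$ of the space $\{y^{(3)}w:y\in\mathrm{End}(V)\}$. Its squared distance from that space is $1-\|E_1x\|_\tau^2$. Hence $\pi_1(g_1)\ge1-4\varepsilon^2$.

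By Lemma 4.3 and cyclic symmetry, each $g_i$ is within $4\varepsilon$ of a unitary $a_i\otimes b_i$. The value of $f$ at the image of $w$ under these unitaries is $\prod_i\tau(a_ib_{i-1}^T)$, with indices modulo $3$. Its real part is at least $1-C\varepsilon^2$. So there are phases $\lambda_i$ with product one such that $\|b_{i-1}-\lambda_i\bar a_i\|_\tau\le C\varepsilon$. Replacing each $b_{i-1}$ by $\lambda_i\bar a_i$ gives an element of $H$. After multiplying $g$ on the right by its inverse, we have
$$\|g_i-1\|_\tau\le C\varepsilon\qquad(i=1,2,3). \tag{4.3}$$

*Step 2: closeness of the partial traces.* Put $b=(E_2g_3)^T$, and let $a$ be its unitary polar factor. Then $\|a-1\|_\tau\le2\|b-1\|_\tau\le C\varepsilon$. We multiply $g$ on the right by $(a\otimes1,1,1\otimes\bar a)\in H$. This preserves (4.3), up to the constant, and makes $b$ positive semidefinite.

For a unit vector $v\in\mathbb C^n$, put $P_1=vv^*\otimes1$ and $P_3=1\otimes\overline{vv^*}$. Define
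$$g_i'=P_i+(1-P_i)g_i(1-P_i)\quad(i=1,3),\qquad g_2'=g_2 .$$
For $i=1,3$, the contraction $g_i'g_i^{-1}$ fixes a subspace of codimension at most $2n$ pointwise. It therefore preserves the orthogonal complement, and it is the average of two unitaries that fix the same subspace. Since $f(gw)$ is multilinear in the $g_i$, inequality (3.1) gives
$$n\,\mathrm{Re}\big(f(g'w)-f(gw)\big)\le12\sigma.$$

Using $P_1^{(1)}w=P_3^{(3)}w$, we compute
$$n\big(f(g'w)-f(gw)\big)=\tau(g_2)-n\langle w,(x\otimes g_2\otimes g_3)w\rangle,\qquad x=P_1g_1+g_1P_1-P_1g_1P_1 .$$
Replacing $g_2$ by $1$ changes the right side by at most $C\varepsilon$. Indeed, for a contraction $x_0$ with $x_0=x_0P_1$, we have
$$|\langle w,(x_0\otimes(g_2-1)\otimes g_3)w\rangle|\le\|x_0\|_\tau\,\|(P_1\otimes(g_2-1)\otimes1)w\|\le\|g_2-1\|_\tau/n .$$
The case $x_0=P_1x_0$ follows by taking adjoints. Writing $T=E_1g_1$, we obtain
$$\mathrm{Re}\big(v^*Tbv+v^*bTv-(v^*Tv)(v^*bv)\big)\ge1-C\sigma. \tag{4.4}$$

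If $bv=\beta v$, the left side equals $\beta\,\mathrm{Re}(v^*Tv)\le\beta$. Thus $\|b-1\|\le C\sigma$. Now (4.4) gives $\mathrm{Re}(v^*Tv)\ge1-C\sigma$ for all unit vectors $v$. So the Hermitian parts of $E_1g_1$ and $E_2g_3$ are at least $1-C\sigma$.

We repeat this argument for the two cyclic shifts of the slots. The further multiplications by elements of $H$ change the partial traces already treated by at most $C\varepsilon$. This holds because $\|E_1(g_i(1\otimes y))\|\le\|y\|_\tau$, and similarly for $E_2$. Since $(g_i-1)^*(g_i-1)=2-g_i-g_i^*$, we arrive at
$$\|E_j((g_i-1)^*(g_i-1))\|\le C\sigma\qquad\text{for all }i,j. \tag{4.5}$$

*Step 3: closeness in the operator norm.* For the isometry $J$ of the first slot, we have $J^*(y\otimes1)J=1\otimes E_1y$ and $J^*(1\otimes y)J=E_2y\otimes1$. So (4.5) gives $\|(g_2\otimes g_3-1)J\|\le C\sqrt\sigma$. By symmetry, $\|\Gamma(g)-1\|\le C\sqrt\sigma$.

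The $i$th component of $\Gamma(g)$ does not depend on $g_i$. Hence Lemma 4.2 applies to the principal logarithm of $g$, with $\delta=C\sqrt\sigma$. By Lemma 4.1, we may then assume that $g=e^\xi$ with skew-Hermitian $\xi\in\mathfrak p$ and $\|\xi\|\le C\sqrt\sigma$. Expanding (2.2) gives
$$\|\Psi(gw)-1-L\xi\|\le C\|\xi\|^2\le C\sigma .$$

Finally, let $v$ be a unit vector in one copy of $V$. Inequality (3.1) for $u=e^{\pm i\sigma vv^*}$ gives
$$\mathrm{Re}\big((e^{\pm i\sigma}-1)\,v^*\Psi(gw)v\big)\le\sigma^2+\varepsilon .$$
So $|\mathrm{Im}(v^*\Psi(gw)v)|\le C\sigma$. Since $L\xi$ is skew-Hermitian, it follows that $\|L\xi\|\le C\sigma$. Lemma 2.3(3) now gives $\|\xi\|_*\le3\|\xi\|\le C\sigma$. ∎
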